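\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\sF{\mathsf{F}}
\def\sG{\mathsf{G}}
\def\sU{\mathsf{U}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Uniqueness for shear thickening fluids]{On uniqueness of weak solutions for a class of shear thickening fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q35, 76A05, 35A02, 35B65}
\keywords{Power-law fluids, uniqueness, $p$-Stokes system, mean oscillation estimates.}

\begin{abstract}
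We study the three-dimensional Navier--Stokes equations with the $p$-Laplacian as the viscous term, under the no-slip condition. J.-L.~Lions constructed weak solutions for $p\ge 11/5$. For initial velocities in $L_2$, their uniqueness has been known when $p\ge 5/2$ and a linear viscosity is added. We prove uniqueness for all $p\ge 11/5$, and show that the linear viscosity is not needed if $p\le 4$. The domain is of class $C^1$, or only Lipschitz if $p>11/5$. For Ladyzhenskaya's model, which involves the symmetric gradient, we lower the exponent $5/2$ to $2.297$. The proofs combine a Jacobian identity for the convective term with an $L_q$-estimate for the nonlinear Stokes system.
\end{abstract}

\maketitle

\section{Introduction}

Fluids whose viscosity grows with the shear rate appear in rheology and in the modeling of turbulence. In a bounded domain $\Omega\subset\bR^3$ they are commonly described by the system
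\begin{equation}\label{sys}
\begin{aligned}
&u_t+(u\cdot\nabla)u-\Div S(\cD u)+\nabla\pi=f,\quad \Div u=0\quad\text{in }(0,T)\times\Omega,\\
&u=0\quad\text{on }(0,T)\times\partial\Omega,\qquad u(0)=u_0,
\end{aligned}
\end{equation}
where the typical stress is
\begin{equation}\label{model}
S(\xi)=(\nu_0+\nu_1|\xi|^{p-2})\xi,\qquad \nu_0\ge0,\quad\nu_1>0,\quad p>2.
\end{equation}
Ladyzhenskaya \cite{La} considered $\cD u=(\nabla u+\nabla u^T)/2$, and Lions \cite[Ch.~2, \S5]{Li} considered $\cD u=\nabla u$. We refer to these as the symmetric and the full gradient models.

By these classical works, weak solutions exist for every solenoidal $u_0\in L_2$ if $p\ge 11/5$, and they are unique if $p\ge5/2$ and $\nu_0>0$. The exponent $11/5$ is a natural threshold. It is the smallest one for which the energy bounds make the solution an admissible test function, and it is the one for which $L_2$ is invariant under the scaling of the equations. Two questions were left open. Is the weak solution unique when $11/5\le p<5/2$? Is it unique when $\nu_0=0$?

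Much is known about the first question when $\nu_0>0$ and the initial velocity is more regular. For the symmetric model, uniqueness then holds for $p\ge11/5$ in the periodic case; see \cite{MNRR}. Under the no-slip condition, strong solutions were constructed in \cite{MNR} for $p\ge 9/4$; see also \cite{BdV}. Uniqueness for regular data was obtained in \cite{BEKP} for $p>11/5$, and by Bul\'{\i}\v{c}ek, Kaplick\'y, and Pra\v{z}\'ak \cite{BKP} for $p\ge11/5$. These results do not prevent two solutions with the same datum in $L_2$ from separating at $t=0$. For such data we are not aware of any improvement of the exponent $5/2$, nor of a uniqueness theorem for weak solutions with $\nu_0=0$. In the opposite direction, for $p<11/5$ distributional solutions outside the energy class are not unique \cite{BMS}.

In this paper we answer the first question for the full gradient model: uniqueness holds in the whole range $p\ge11/5$. For the same model we answer the second question when $11/5\le p\le4$; see Theorem \ref{thm1}. For the symmetric model our result is partial. We obtain uniqueness when $\nu_0>0$ and $p>2.2969\ldots$; see Theorem \ref{thm2}.

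If $w$ is the difference of $u$ and another solution, the classical argument controls $\int (w\cdot\nabla)u\cdot w\,dx$ by the linear viscosity. We instead write $w=\curl\psi$ and turn this integral into the pairing of $\psi$ with the Jacobians $\nabla w_j\times\nabla u_j$. This structure is familiar from compensated compactness \cite{We,CLMS}. Its advantage here is that $\nabla w$ occurs only multiplied by $\nabla u$, so that the nonlinear viscosity can be used. This settles the case $12/5\le p\le4$. Below $12/5$ one needs a bound for $\|\nabla u(t)\|_{L_q}$ with some $q>p$, valid up to the boundary, and having the exact rate dictated by scaling as $t\to0$.

Our proof of this bound shares its outline with the method by which Dong and Kim \cite{DK} proved $L_p$-estimates for non-local equations with measurable kernels, and which goes back to \cite{Iw,DM,Kr}. In each ball the solution is split into two parts. One carries the data and is handled by the energy estimate. The other solves a homogeneous equation, and its mean oscillations are estimated using translation invariance. The maximal function then gives a global bound. No representation formula is involved, so the method suits a nonlinear system in a rough domain. Our homogeneous solutions are not known to have H\"older continuous gradients. We therefore estimate their translations in an integral norm, following Savar\'e \cite{Sa}, and replace the Fefferman--Stein theorem by the level set argument of \cite{CP,Sh,AM}. In \cite{DK} a non-local term is bounded by a geometrically weighted sum over dyadic scales, and hence by a maximal function. We prove a similar bound, in the time variable, for the potential $\psi$. This is how we reach the critical exponent $p=11/5$.

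The resulting $L_q$-estimate for the stationary system is Theorem \ref{thm3}. Related estimates were proved in \cite{DiK} in the interior, in \cite{BC} for sufficiently flat domains, and in \cite{BS} for the linear system in Lipschitz domains.

The results are stated in Section \ref{sec2}. Section \ref{sec3} contains the $L_2$-estimate for the difference of two solutions. Homogeneous solutions and their mean oscillations are studied in Sections \ref{sec4} and \ref{sec5}. We derive the $L_q$-estimates in Section \ref{sec6} and finish the proof of uniqueness in Section \ref{sec7}.

\section{Main results}\label{sec2}

\subsection{Function spaces and notation}
Throughout, $\Omega\subset\bR^3$ is a bounded Lipschitz domain. Thus there are $\gamma,R_0>0$ such that, for each $x_0\in\partial\Omega$ and in suitable orthonormal coordinates with origin $x_0$,
\begin{equation}\label{graph}
\Omega\cap B_{R_0}=\{x_3>\phi(x')\}\cap B_{R_0},\qquad \phi(0)=0,\quad|\nabla\phi|\le\gamma\ \text{ in }\bR^2.
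\end{equation}
If $\Omega$ is of class $C^1$, then $\gamma$ can be made arbitrarily small by decreasing $R_0$. We put
$$
q^*=2p\quad\text{if $\Omega$ is of class $C^1$},\qquad q^*=3p/2\quad\text{otherwise}.
$$

Functions on $\Omega$ are extended by zero, and $\|\cdot\|_q$ is the norm of $L_q(\bR^3)$. We write $p'=p/(p-1)$, $(g)_B$ for the average of $g$ over $B$, $\cM$ for the centered maximal operator, and $\kappa B$ for the concentric dilate of a ball $B$. The letter $N$ denotes constants which may change from line to line.

For a bounded open set $U$, let $V(U)$ be the space of divergence free fields in $W^1_p(\bR^3)$ which vanish a.e.\ outside $U$, with the norm $\|\nabla v\|_p$. Let $V=V(\Omega)$ and let $H$ be its closure in $L_2$. Smooth divergence free fields with compact support in $\Omega$ are dense in $V$. We use Korn's inequalities in two forms. First, $\|\nabla v\|_p\le N(p)\|\cD v\|_p$ on $V(U)$. Second, if $U$ is a bounded convex domain, $v\in W^1_p(U)$, and $p\le q<\infty$, then
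\begin{equation}\label{korn}
\|\nabla v\|_{L_q(U)}\le N\|\cD v\|_{L_q(U)}+N\|\nabla v\|_{L_p(U)}.
\end{equation}

Let $p\ge2$, $\nu\in(0,1]$, $\delta\in\{0,1\}$, and
$$
J(\xi,\zeta)=(\delta+|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2.
$$
We assume that $S=W'$, where $W$ is a $C^1$ function of $3\times3$ matrices (symmetric ones in the symmetric model), that $W(0)=0$ and $S(0)=0$, and that
\begin{equation}\label{S}
\begin{aligned}
(S(\xi)-S(\zeta)):(\xi-\zeta)&\ge\nu J(\xi,\zeta),\\
|S(\xi)-S(\zeta)|\,|\xi-\zeta|&\le\nu^{-1}J(\xi,\zeta).
\end{aligned}
\end{equation}
The stress \eqref{model} satisfies \eqref{S} with $\delta=0$ if $\nu_0=0$, and with $\delta=1$ if $\nu_0>0$. Note that
\begin{equation}\label{J}
|\xi-\zeta|^p\le J(\xi,\zeta),\qquad \big||\xi|^{p/2}-|\zeta|^{p/2}\big|^2\le NJ(\xi,\zeta).
\end{equation}
Since $|\xi|+|\xi+t(\zeta-\xi)|\ge t(|\xi|+|\zeta|)$ for $t\in[0,1]$, integration of \eqref{S} along a segment gives
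\begin{equation}\label{convex}
W(\zeta)-W(\xi)-S(\xi):(\zeta-\xi)\ge(\nu/p)J(\xi,\zeta).
\end{equation}
For matrix fields $\xi,\zeta$, H\"older's inequality gives
\begin{equation}\label{flux}
\|S(\xi)-S(\zeta)\|_{L_{p'}(U)}\le N\|J(\xi,\zeta)\|_{L_1(U)}^{1/2}\,\big\|1+|\xi|+|\zeta|\big\|_{L_p(U)}^{(p-2)/2}.
\end{equation}
We also set
$$
\Phi(v)=1+\int_\Omega W(\cD v)\,dx,\qquad b(u,v,w)=\int_\Omega(u\cdot\nabla)v\cdot w\,dx.
$$
On $V$, $\Phi(v)$ is comparable to $1+\|\nabla v\|_p^p$.

Let $p\ge11/5$ and $T<\infty$. A \emph{weak solution} of \eqref{sys} is a function $u\in L_\infty(0,T;H)\cap L_p(0,T;V)$ such that $u(0)=u_0$ and, for all $\varphi\in V$,
$$
\frac{d}{dt}\int u\cdot\varphi\,dx+b(u,u,\varphi)+\int S(\cD u):\cD\varphi\,dx=\int f\cdot\varphi\,dx
$$
in the sense of distributions on $(0,T)$. Such a function belongs to $L_{5p/3}((0,T)\times\Omega)$, and $5p/3\ge2p'$. Hence, if $f\in L_{p'}(0,T;V^*)$, then $u_t\in L_{p'}(0,T;V^*)$ and $u\in C([0,T];H)$, and all functions in $L_p(0,T;V)$ are admissible test functions. Existence is classical \cite{La,Li}, so we discuss only uniqueness.

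\subsection{Main theorems}

\begin{theorem}[Full gradient model]\label{thm1}
Let $\cD u=\nabla u$ and $p\ge11/5$. If $\delta=0$, assume that $p\le4$. If $p=11/5$, assume that $\Omega$ is of class $C^1$. Then for any $u_0\in H$ and $f\in L_2((0,T)\times\Omega)$ the weak solution $u$ of \eqref{sys} is unique. If $p>11/5$, then every weak solution $v$ with the same force satisfies
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|v(t)-u(t)\|_2\le N\|v(0)-u(0)\|_2,
\end{equation}
where $N$ depends only on $p,\nu,\Omega,T$, and the $L_2$ norms of $u_0$ and $f$.
\end{theorem}

\begin{theorem}[Symmetric model]\label{thm2}
Let $\cD u=(\nabla u+\nabla u^T)/2$ and $\delta=1$. Assume that
$$
p>\frac{8+\sqrt{14}}5=2.3483\ldots,
$$
or that $\Omega$ is of class $C^1$ and
$$
p>\frac{59+\sqrt{1081}}{40}=2.2969\ldots.
$$
Then for any $u_0\in H$ and $f\in L_2((0,T)\times\Omega)$ the weak solution of \eqref{sys} is unique, and \eqref{lip} holds.
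\end{theorem}

Both theorems rest on the following estimate, which is valid for either model.

\begin{theorem}[$L_q$-estimate]\label{thm3}
Let $2\le p<q<q^*$, $s=q/(p-1)$, and $g,F\in L_s(\Omega)$. Suppose that $u\in V$ satisfies
\begin{equation}\label{stat}
\int S(\cD u):\cD\varphi\,dx=\int(g\cdot\varphi+F:\nabla\varphi)\,dx,\qquad\varphi\in V.
\end{equation}
Then for every $R\in(0,1]$,
\begin{equation}\label{cz}
\|\nabla u\|_q\le N\big(1+\|F\|_s+R\|g\|_s\big)^{1/(p-1)}+NR^{3/q-3/p}\|\nabla u\|_p,
\end{equation}
where $N=N(p,q,\nu,\Omega)$ is independent of $R$.
\end{theorem}

\begin{remark}
For $p\ge12/5$, the proof of Theorem \ref{thm1} allows any force $f\in L_{p'}(0,T;V^*)$.
\end{remark}

\begin{remark}
We do not settle the full gradient model with $\delta=0$ and $p>4$. Nor do we settle the symmetric model with $\delta=0$, or with $p$ between $11/5$ and the exponents in Theorem \ref{thm2}. For the symmetric model with $\delta=0$ in two dimensions, see Remark \ref{rem2d}.
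\end{remark}

\section{$L_2$-estimate}\label{sec3}

For $w\in V$, define its vector potential in $\bR^3$ by
\begin{equation}\label{psi}
\psi=\curl(-\Delta)^{-1}w.
\end{equation}
Then $\curl\psi=w$, $\|\psi\|_6\le N\|w\|_2$, and $\|\psi\|_\infty\le N\|w\|_6$.

\begin{lemma}\label{lemjac}
For $u,w\in V$ we have
$$
b(w,u,w)=\sum_{j=1}^3\int\psi\cdot(\nabla w_j\times\nabla u_j)\,dx.
$$
\end{lemma}

\begin{proof}
Both sides are continuous on $V\times V$, so we may take $u,w$ smooth and compactly supported. Then
$$
b(w,u,w)=\sum_j\int\curl\psi\cdot(w_j\nabla u_j)\,dx=\sum_j\int\psi\cdot\curl(w_j\nabla u_j)\,dx,
$$
and $\curl(w_j\nabla u_j)=\nabla w_j\times\nabla u_j$.
\end{proof}

\begin{lemma}\label{lemb}
Let $u,v\in V$, $w=v-u$, and $X=\|J(\cD u,\cD v)\|_1^{1/2}$. Then
\begin{equation}\label{bw}
|b(w,u,w)|\le\frac\nu2X^2+N\Theta(u)\|w\|_2^2
\end{equation}
in each of the following cases:
\begin{enumerate}
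\item[(i)] $\cD=\nabla$, $p\le4$, and $\Theta(u)=\big\||\nabla u|^{(4-p)/2}\big\|_{L_3(\Omega)}^2$;
\item[(ii)] $\delta=1$, $2\le q<\infty$, and $\Theta(u)=\|\nabla u\|_q^{2q/(2q-3)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), Lemma \ref{lemjac} gives
\begin{equation}\label{bpsi}
|b(w,u,w)|\le\int_\Omega|\psi|\,|\nabla u|^{(4-p)/2}J(\nabla u,\nabla v)^{1/2}\,dx.
\end{equation}
By H\"older's inequality with the exponents $6,3,2$, this is at most $N\|w\|_2\Theta(u)^{1/2}X$. Case (ii) is the classical estimate. Here $\|\nabla w\|_2\le NX$, so that
$$
|b(w,u,w)|\le\|\nabla u\|_q\|w\|_{2q'}^2\le N\|\nabla u\|_q\|w\|_2^{2-3/q}X^{3/q}.
$$
In both cases Young's inequality yields \eqref{bw}.
\end{proof}

Now let $u,v$ be weak solutions with the same force, and let $w=v-u$. We test the difference of the equations with $w$. Since $b(v,w,w)=0$,
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\|w\|_2^2+\nu X^2\le|b(w,u,w)|.
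\end{equation}
By Lemma \ref{lemb} and Gronwall's inequality, for $0\le s\le t\le T$,
\begin{equation}\label{gron}
\|w(t)\|_2\le\|w(s)\|_2\exp\Big(N\int_s^t\Theta(u)\,d\tau\Big)
\end{equation}
whenever the integral is finite.

\begin{corollary}\label{coreasy}
Theorem \ref{thm1} holds for $p\ge12/5$, and Theorem \ref{thm2} holds for $p\ge5/2$.
\end{corollary}

\begin{proof}
If $12/5\le p\le4$, then $3(4-p)/2\le p$, and so $\Theta(u)\le N\Phi(u)$ in case (i). If $p\ge5/2$, the same is true in case (ii) with $q=p$. Since $\Phi(u)$ is integrable in time by the energy estimate, \eqref{gron} applies with $s=0$.
\end{proof}

\begin{remark}\label{rem2d}
In a bounded planar domain, the same argument proves uniqueness for the symmetric model with $\delta=0$ and $2<p\le4$. Write $w=(-\partial_2\psi,\partial_1\psi)$, where $\psi$ has mean zero in a disc containing $\Omega$. The matrix $\cD u$ is symmetric and trace free, and $\int\cD u:\nabla^2(\psi^2)\,dx=0$. Hence
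$$
b(w,u,w)=-\int\cD u:\nabla\psi\otimes\nabla\psi\,dx=\int\psi\,\cD u:\nabla^2\psi\,dx.
$$
The trace free part of $\nabla^2\psi$ has the same norm as $\cD w$. Therefore $|b(w,u,w)|\le\|\psi\|_{L_{p/(p-2)}(\Omega)}\|\nabla u\|_p^{(4-p)/2}X$. This gives \eqref{bw} with $\Theta(u)=\|\nabla u\|_p^{4-p}$, which is integrable in time.
\end{remark}

\section{Estimates for homogeneous solutions}\label{sec4}

A divergence free field $v\in W^1_p(\bR^3)$ is called a \emph{homogeneous solution} in $U$ if $\int S(\cD v):\cD\varphi\,dx=0$ for all $\varphi\in V(U)$. Rotations of the coordinates preserve \eqref{S}, and the dilations $v\mapsto v(r\,\cdot)/r$ do not change $S$.

Fix $\gamma\ge1$. Let $G$ be either $\bR^3$ or a set $\{x_3>\phi(x')\}$ with $\phi(0)=0$ and $|\nabla\phi|\le\gamma$. We call $G$ \emph{flat} if $G=\bR^3$ or $\phi=0$. Set
$$
Q_\rho=\{|x'|<\rho,\ |x_3|<5\gamma\rho\},\qquad\cC=\{h:h_3\ge\gamma|h'|\},\qquad\kappa_0=21\gamma.
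$$
Then $B_1\subset Q_1$, $Q_4\subset B_{\kappa_0}$, and $G+h\subset G$ for $h\in\cC$. The set $Q_\rho\cap G$ is star-shaped with respect to the ball $B_\rho(4\gamma\rho e_3)$. By Bogovski\u{\i}'s theorem \cite[Sec.~III.3]{Ga}, every $g\in L_p(Q_\rho\cap G)$ with mean zero is thus the divergence of a field $z\in\mathring W^1_p(Q_\rho\cap G)$ such that $\|\nabla z\|_p\le N(p,\gamma)\|g\|_p$.

Part (i) of the next lemma is Savar\'e's argument \cite{Sa} with a solenoidal correction. Part (ii) is a difference quotient argument; cf.\ \cite{DiK}.

\begin{lemma}\label{lemtrans}
Let $v$ be a homogeneous solution in $Q_4\cap G$ which vanishes in $Q_4\setminus G$. Put $v_h=v(\cdot-h)$, where $|h|\le1$, and
$$
E=\int_{Q_4}(1+|\nabla v|^p)\,dx,\qquad I(\rho)=\int_{Q_\rho}J(\cD v,\cD v_h)\,dx.
$$
Then, with $N=N(p,\nu,\gamma)$,
\begin{enumerate}
\item[(i)] $I(2)\le N|h|E$ if $h\in\cC$;
\item[(ii)] $I(2)\le N|h|^2E$ if $G$ is flat and $h_3=0$.
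\end{enumerate}
\end{lemma}

\begin{proof}
Let $2\le\rho<\rho'\le3$. Take $\eta\in C_0^\infty(Q_{\rho'})$ such that $0\le\eta\le1$, $\eta=1$ in $Q_\rho$, and $|\nabla\eta|\le N/(\rho'-\rho)$. In both cases $G+h\subset G$, so $\eta(v_h-v)$ vanishes outside $Q_{\rho'}\cap G$. Its divergence $\nabla\eta\cdot(v_h-v)$ has mean zero, and $\|v_h-v\|_{L_p(Q_3)}\le|h|E^{1/p}$. Subtracting a Bogovski\u{\i} field from $\eta(v_h-v)$, we get $\varphi\in V(Q_{\rho'}\cap G)$ with
\begin{equation}\label{test}
\cD\varphi=\eta\,\cD(v_h-v)+\cR,\qquad\|\cR\|_p\le\frac{N|h|E^{1/p}}{\rho'-\rho},
\end{equation}
where $\cR=0$ outside $Q_{\rho'}$.

(i) Take $\rho=2$ and $\rho'=3$. By \eqref{convex}, \eqref{test}, and the equation for $v$,
\begin{align*}
\frac\nu pI(2)&\le\int\eta\big(W(\cD v_h)-W(\cD v)\big)\,dx-\int\eta\,S(\cD v):\cD(v_h-v)\,dx\\
&=\int\big(\eta(x+h)-\eta(x)\big)W(\cD v)\,dx+\int S(\cD v):\cR\,dx\le N|h|E.
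\end{align*}

(ii) Now $v_h$ is also a homogeneous solution in $Q_3\cap G$. We test both equations with $\varphi$ and use \eqref{S}, \eqref{flux}, and \eqref{test}:
$$
\nu I(\rho)\le-\int\big(S(\cD v_h)-S(\cD v)\big):\cR\,dx\le\frac{N|h|E^{1/2}}{\rho'-\rho}I(\rho')^{1/2}.
$$
With $\rho_n=3-2^{-n}$, it follows that
$$
I(\rho_n)\le\tfrac18I(\rho_{n+1})+N4^n|h|^2E,\qquad n\ge0.
$$
Since $I(3)<\infty$, iterating this inequality proves (ii).
\end{proof}

\section{Mean oscillation estimates}\label{sec5}

Let $(k_1,k_2,k_3)=(1,1,2)$ if $G$ is flat, and $(k_1,k_2,k_3)=(2,2,2)$ otherwise. For $j\ge0$, let $\cP_j$ be the dyadic partition of $\bR^3$ into boxes with sides $2^{-jk_1},2^{-jk_2},2^{-jk_3}$.

\begin{lemma}[Mean oscillation estimate]\label{lemosc}
Let $v$ and $E$ be as in Lemma \ref{lemtrans}. Fix $\chi\in C_0^\infty(Q_2)$ with $\chi=1$ in $Q_1$, and set $\omega=\chi|\cD v|^{p/2}$. Then
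\begin{equation}\label{osc}
\sum_{P\in\cP_j}\int_P|\omega-(\omega)_P|^2\,dx\le N4^{-j}E,\qquad j\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Let $d(h)=\|\omega(\cdot-h)-\omega\|_2$. This function is even, subadditive, and bounded by $NE^{1/2}$. By \eqref{J} and Lemma \ref{lemtrans}(i), $d(h)^2\le N|h|E$ for $h\in\cC$. Any $h\in\bR^3$ is the difference of the vectors $h+2\gamma|h|e_3$ and $2\gamma|h|e_3$ in $\cC$, so the same bound holds for all $h$. If $G$ is flat and $h_3=0$, then $d(h)^2\le N|h|^2E$ by Lemma \ref{lemtrans}(ii). Consequently $d(h)^2\le N4^{-j}E$ in the box $\Pi_j=\{|h_i|<2^{-jk_i},\ i=1,2,3\}$. For $P\in\cP_j$,
$$
\int_P|\omega-(\omega)_P|^2\,dx\le\frac1{|P|}\int_{\Pi_j}\int_P|\omega(x-h)-\omega(x)|^2\,dx\,dh.
$$
We sum over $P$ and note that $|\Pi_j|=8|P|$.
\end{proof}

\begin{corollary}\label{corrh}
Let $r>0$, and let $v$ be a homogeneous solution in $B_{\kappa_0r}\cap G$ which vanishes in $B_{\kappa_0r}\setminus G$. Let $p\le q<3p/2$, or $p\le q<2p$ if $G$ is flat. Then
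\begin{equation}\label{rh}
(|\nabla v|^q)_{B_r}^{p/q}\le N(1+|\nabla v|^p)_{B_{\kappa_0r}}.
\end{equation}
Moreover, for $h\in\cC$ with $|h|\le r$,
\begin{equation}\label{shift}
\big(|S(\cD v_h)-S(\cD v)|^{p'}\big)_{B_r}\le N(|h|/r)^{p'/2}(1+|\nabla v|^p)_{B_{\kappa_0r}}.
\end{equation}
Here $N=N(p,q,\nu,\gamma)$.
\end{corollary}

\begin{proof}
By dilation, let $r=1$. Then \eqref{shift} follows from \eqref{flux} and Lemma \ref{lemtrans}(i). For \eqref{rh}, put $m=2q/p$ and $k=k_1+k_2+k_3$. The condition on $q$ means that $k(1/2-1/m)<1$. Let $\omega_j$ be equal to $(\omega)_P$ on each $P\in\cP_j$. The function $\omega_{j+1}-\omega_j$ is constant on boxes of volume $2^{-(j+1)k}$. Hence by \eqref{osc},
$$
\|\omega_{j+1}-\omega_j\|_m\le2^{(j+1)k(1/2-1/m)}\|\omega_{j+1}-\omega_j\|_2\le N2^{jk(1/2-1/m)-j}E^{1/2}.
$$
Also $\|\omega_0\|_m\le\|\omega\|_2\le NE^{1/2}$. Summing in $j$, we get $\|\omega\|_m\le NE^{1/2}$. Thus $\|\cD v\|_{L_q(B_1)}^p\le NE$, and \eqref{korn} gives \eqref{rh}.
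\end{proof}

We now return to the equation \eqref{stat}. Given $R\in(0,1]$, denote
$$
\sU=|\nabla u|^p,\qquad\sF=1_\Omega\big(1+|F|^{p'}+|Rg|^{p'}\big).
$$

\begin{proposition}\label{propdec}
Let $p<q<q^*$, and let $u\in V$ satisfy \eqref{stat}. There are $N_0,\kappa\ge1$, depending only on $p,q,\nu,\Omega$, with the following property. For each $\varepsilon\in(0,1)$ there is $r_0=r_0(\varepsilon,p,q,\nu,\Omega)>0$ such that, in every ball $B$ of radius $r\le r_0R$, one can write $\nabla u=A_1+A_2$ with
\begin{equation}\label{dec}
(|A_1|^q)_B^{p/q}\le N_0(\sU+\sF)_{\kappa B},\qquad(|A_2|^p)_B\le(\varepsilon\sU+N_0\sF)_{\kappa B}.
\end{equation}
\end{proposition}

\begin{proof}
We use Corollary \ref{corrh} with $\gamma=1$ if $\Omega$ is of class $C^1$, and otherwise with some $\gamma\ge1$ for which \eqref{graph} holds. Let $\kappa=9\kappa_0^3$ and $\kappa r_0\le\min\{1,R_0\}$. We may assume that $B$ meets $\Omega$.

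In each case below we choose a ball $B'$ such that $B\subset B'\subset\kappa B$. It either lies in $\Omega$ or has its center on $\partial\Omega$, so that $1\le N(\sF)_{B'}$. Let $v$ minimize $\int W(\cD v)\,dx$ over $u+V(\Omega\cap B')$. Then $v\in V$ is a homogeneous solution in $\Omega\cap B'$. Testing both equations with $u-v$, we get
$$
\nu\|\cD(u-v)\|_p^p\le\int\big(g\cdot(u-v)+F:\nabla(u-v)\big)\,dx.
$$
The radius of $B'$ is at most $R$. Therefore, by the Korn and Poincar\'e inequalities,
\begin{equation}\label{comp}
(|\nabla(u-v)|^p)_{B'}\le N(\sF)_{B'},\qquad(1+|\nabla v|^p)_{B'}\le N(\sU+\sF)_{B'}.
\end{equation}

\emph{Case 1: $\kappa_0B\subset\Omega$.} Take $B'=\kappa_0B$, $A_1=\nabla v$, and $A_2=\nabla(u-v)$. Then \eqref{dec} follows from \eqref{comp} and \eqref{rh} with $G=\bR^3$.

In the remaining cases $\kappa_0B$ contains a point of $\partial\Omega$. We use the coordinates \eqref{graph} at this point. Then $B\subset B_\rho$, where $\rho=2\kappa_0r$.

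\emph{Case 2: $\Omega$ is not of class $C^1$.} Here $q<3p/2$. Take $B'=B_{\kappa_0\rho}$ and argue as in Case 1, with $G=\{x_3>\phi(x')\}$.

\emph{Case 3: $\Omega$ is of class $C^1$.} Take $\rho_1=4\kappa_0\rho$ and $B'=B_{\kappa_0\rho_1}$. Let $\theta\in(0,1/(8\kappa_0))$ be specified later. If $r_0$ is small, we may assume that $|\nabla\phi|\le\theta$. Set
$$
\tau=\theta\rho_1\le\rho/2,\quad h=2\tau e_3,\quad B''=B_{2\kappa_0\rho}(-\tau e_3),\quad D=B''\cap\{x_3>-\tau\}.
$$
Since $|\phi(x')|\le\tau$ for $|x'|\le\rho_1$, we have
$$
v=0\quad\text{in }B''\setminus D,\qquad D+h\subset\Omega\cap B_{\rho_1}.
$$
Let $\tilde v$ minimize $\int W(\cD\tilde v)\,dx$ over $v+V(D)$, and let $z=\tilde v-v$. We test the equation for $\tilde v$ with $z$, and the equation for $v$ with $z(\cdot-h)\in V(\Omega\cap B')$. This gives
\begin{align*}
\nu\|\cD z\|_p^p&\le\int\big(S(\cD\tilde v)-S(\cD v)\big):\cD z\,dx\\
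&=\int_D\big(S(\cD v(x+h))-S(\cD v(x))\big):\cD z(x)\,dx.
\end{align*}
By H\"older's and Korn's inequalities and \eqref{shift} with $r=\rho_1$,
\begin{equation}\label{flat}
(|\nabla z|^p)_{B'}\le N\theta^{p'/2}(1+|\nabla v|^p)_{B'},
\end{equation}
where $N$ does not depend on $\theta$. Now let $A_1=\nabla\tilde v$ and $A_2=\nabla(u-v)-\nabla z$. Note that $B\subset B_{2\rho}(-\tau e_3)$. The first inequality in \eqref{dec} follows from the flat case of \eqref{rh}, applied to $\tilde v$ in $B''$, together with \eqref{comp} and \eqref{flat}. The second follows from \eqref{comp} and \eqref{flat} once $\theta$ is small in terms of $\varepsilon$.
\end{proof}

\section{$L_q$-estimates}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $q_1\in(q,q^*)$, and let $m=q/p$ and $m_1=q_1/p$. We apply Proposition \ref{propdec} with $q_1$ in place of $q$. Let $K\ge1$ and $\varepsilon\in(0,1)$ be specified later, and put
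$$
\tilde\sF=N_0\sF/\varepsilon,\qquad\sG=\sU+\tilde\sF,\qquad\Lambda_0=N_1\big(R^{-3}\|\sU\|_1+R^{-3/m}\|\sF\|_m\big).
$$
Here $N_1\ge1$ is chosen, independently of $R$, so large that the average of $\sG$ over any ball of radius at least $r_0R/5$ is at most $\Lambda_0$.

Let $\Lambda>\Lambda_0$. If $\cM\sG(x)>\Lambda$, there is a largest radius $r_x$ such that $(\sG)_{B_{r_x}(x)}=\Lambda$, and $r_x<r_0R/5$. By Vitali's lemma, we can select disjoint balls $B^i$ among these so that the balls $5B^i$ cover $\{\cM\sG>\Lambda\}$. They also cover $\{\sU>K\Lambda\}$ up to a null set, and
$$
(\sG)_{5\kappa B^i}\le\Lambda,\qquad\Lambda|B^i|\le2\int_{B^i\cap\{\sG>\Lambda/2\}}\sG\,dx.
$$
In $5B^i$ we have $\nabla u=A_1+A_2$, where
$$
(|A_1|^{q_1})_{5B^i}\le(N_0\Lambda)^{m_1},\qquad(|A_2|^p)_{5B^i}\le\varepsilon\Lambda.
$$
Since $\sU\le2^p\max\{|A_1|^p,|A_2|^p\}$, on $5B^i\cap\{\sU>K\Lambda\}$ we have
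$$
\sU\le2^p|A_2|^p+2^{q_1}(K\Lambda)^{1-m_1}|A_1|^{q_1}.
$$
Integrating and summing in $i$, we obtain
$$
\int_{\{\sU>K\Lambda\}}\sU\,dx\le N_2(\varepsilon+K^{1-m_1})\Big(\int_{\{\sU>\Lambda/4\}}\sU\,dx+\int_{\{\tilde\sF>\Lambda/4\}}\tilde\sF\,dx\Big),
$$
with $N_2$ independent of $K$ and $\varepsilon$. Choose first $K$ and then $\varepsilon$ so that
$$
N_2(4K)^{m-1}(\varepsilon+K^{1-m_1})\le1/2.
$$
We multiply the previous inequality by $\Lambda^{m-2}$ and integrate over $(\Lambda_0,L)$. The first term on the right is then finite, and can be absorbed up to the contribution of the levels below $K\Lambda_0$. Letting $L\to\infty$, we get
$$
\|\sU\|_m^m\le N\Lambda_0^{m-1}\|\sU\|_1+N\|\sF\|_m^m\le NR^{3-3m}\|\sU\|_1^m+N\|\sF\|_m^m,
$$
where we used $\|\sU\|_1\le R^3\Lambda_0$. This is \eqref{cz}.
\end{proof}

For $p\le q<q^*$, define
\begin{equation}\label{ab}
\alpha=\alpha_q=\frac{5q-6}{q(5p-6)},\qquad\beta=\beta_q=\frac{6(q-p)}{q(5p-6)}.
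\end{equation}
Then $\alpha=(1+\beta)/p$, $0\le\beta<1$, and $\beta\le\alpha$.

\begin{corollary}\label{corell}
Let $2\le p<4$ and $p\le q<q^*$. Let $u\in V$ satisfy \eqref{stat} with $F=0$ and $g\in L_2(\Omega)$. Then for any number $\Gamma\ge\|g\|_2+\Phi(u)$,
$$
\|\nabla u\|_q\le N\Phi(u)^{\alpha-\beta}\Gamma^\beta,\qquad N=N(p,q,\nu,\Omega).
$$
\end{corollary}

\begin{proof}
The claim is trivial for $q=p$, and $\alpha,\beta$ are affine in $1/q$. By H\"older's inequality, it is enough to consider $q\in(2(p-1),q^*)$. Then $s=q/(p-1)\in(2,4)$. Define $R\in(0,1]$ by
$$
R^{5/2-3/p}=\Phi(u)^{1/p'}/\Gamma,
$$
and let $g_R=(1-R^2\Delta)^{-1}g$ in $\bR^3$. Then \eqref{stat} holds with $(g_R,R^2\nabla g_R)$ in place of $(g,F)$. By the Sobolev embedding and scaling,
$$
R\|g_R\|_s+\|R^2\nabla g_R\|_s\le NR^{3/s-1/2}\Gamma=N\big(R^{3/q-3/p}\Phi(u)^{1/p}\big)^{p-1}.
$$
Thus \eqref{cz} gives $\|\nabla u\|_q\le NR^{3/q-3/p}\Phi(u)^{1/p}=N\Phi(u)^{\alpha-\beta}\Gamma^\beta$.
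\end{proof}

Next we apply this estimate to the evolution problem. From now on, $N$ may also depend on $T$ and on the $L_2$ norms of $u_0$ and $f$.

\begin{proposition}\label{propsm}
Let $11/5\le p\le5/2$, and assume that $\cD=\nabla$ or $\delta=1$. Let $u$ be any weak solution with $u_0\in H$ and $f\in L_2((0,T)\times\Omega)$. Then for $p\le q<q^*$ and $0<t\le T$,
\begin{equation}\label{smooth}
\Big(\frac1t\int_{t/2}^t\|\nabla u\|_q^2\,d\tau\Big)^{1/2}\le Nt^{-\alpha}\Big(\int_{t/4}^{t/2}\Phi(u)\,d\tau\Big)^{\alpha-\beta/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $M$ be the average of $\Phi(u)$ over $(t/4,t/2)$. Choose $s$ in this interval such that $u(s)\in V$ and $\Phi(u(s))\le M$.

\emph{Step 1: approximation.} We use Leray's regularization. Let $\varrho_n$ be a standard mollifier in $\bR^3$ at the scale $1/n$. We claim that there is $u_n\in C([s,T];H)\cap L_p(s,T;V)$ such that $u_n(s)=u(s)$ and, for all $\varphi\in V$,
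\begin{equation}\label{reg}
\langle\partial_\tau u_n,\varphi\rangle+b(\varrho_n*u_n,u_n,\varphi)+\int S(\cD u_n):\cD\varphi\,dx=\int f\cdot\varphi\,dx.
\end{equation}
Replace $\varrho_n*u_n$ by $\varrho_n*y$, where $y\in C([s,T];H)$ is given. This drift is bounded and divergence free, so the problem is monotone and coercive. It has a unique solution $\hat y$ (see \cite[Sec.~III.4]{Sho}), whose energy bounds do not depend on $y$. On a time interval $I$, two such solutions with the same initial value satisfy
$$
\sup_I\|\hat y_1-\hat y_2\|_2\le N(n)\sup_I\|y_1-y_2\|_2\int_I\|\nabla\hat y_1\|_2\,d\tau,
$$
and the last integral is at most $N|I|^{1/p'}$. The claim follows from the contraction principle on consecutive intervals of equal length. With $\Phi_n=\Phi(u_n)$, the energy estimate reads
\begin{equation}\label{en}
\sup_{[s,T]}\|u_n\|_2^2+\int_s^T\Phi_n\,d\tau\le N,
\end{equation}
where $N$ is independent of $n$ and $s$.

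\emph{Step 2: uniform bounds.} The function $c_n=((\varrho_n*u_n)\cdot\nabla)u_n$ belongs to $L_2((s,T)\times\Omega)$. The functional $\Phi$, extended by $+\infty$ to $H\setminus V$, is convex and lower semicontinuous on $H$. Thus \eqref{reg} is the gradient flow of $\Phi$ with a right-hand side in $L_2(s,T;H)$ and an initial value in $V$. By \cite[Th\'eor\`eme 3.6]{Br}, in this situation $\partial_\tau u_n\in L_2(s,T;H)$, $\Phi_n$ is absolutely continuous on $[s,T]$, and
\begin{equation}\label{chain}
\|\partial_\tau u_n\|_2^2+\Phi_n'=\int(f-c_n)\cdot\partial_\tau u_n\,dx\quad\text{a.e.}
\end{equation}
At almost every time, Corollary \ref{corell} applies with $g=f-c_n-\partial_\tau u_n$. It gives
\begin{equation}\label{slice}
\|\nabla u_n\|_q\le N\Phi_n^{\alpha-\beta}\Gamma_n^\beta,\qquad\Gamma_n:=\|f\|_2+\|c_n\|_2+\|\partial_\tau u_n\|_2+\Phi_n.
\end{equation}
By the Gagliardo--Nirenberg inequality
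\begin{equation}\label{gn}
\|y\|_6\le N\|y\|_2^{1-\vartheta}\|\nabla y\|_p^\vartheta,\qquad\vartheta=\frac{2p}{5p-6}<1,
\end{equation}
and \eqref{en}, we have $\|u_n\|_6\le N\Phi_n^{2/(5p-6)}$. Since $p\ge11/5$,
$$
\frac2{5p-6}+\alpha_3=\frac5{5p-6}\le1.
$$
Using \eqref{slice} with $q=3$, and $\Phi_n\ge1$, we find
$$
\|c_n\|_2\le\|u_n\|_6\|\nabla u_n\|_3\le N\Phi_n^{1-\beta_3}\Gamma_n^{\beta_3}\le\tfrac15\Gamma_n+N\Phi_n.
$$
Hence $\|c_n\|_2\le\frac14(\|\partial_\tau u_n\|_2+\|f\|_2)+N\Phi_n$, and \eqref{chain} yields
$$
\tfrac12\|\partial_\tau u_n\|_2^2+\Phi_n'\le N\big(\|f\|_2^2+\Phi_n\big)\Phi_n.
$$
By Gronwall's inequality and \eqref{en},
\begin{equation}\label{unif}
\sup_{[s,T]}\Phi_n+\int_s^T\Gamma_n^2\,d\tau\le NM.
\end{equation}
Now \eqref{slice}, \eqref{unif}, and H\"older's inequality give
\begin{equation}\label{smoothn}
\Big(\frac1t\int_{t/2}^t\|\nabla u_n\|_q^2\,d\tau\Big)^{1/2}\le NM^{\alpha-\beta}(M/t)^{\beta/2}=Nt^{-\alpha}(tM)^{\alpha-\beta/2}.
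\end{equation}
They also show that $\int_s^T\|\nabla u_n\|_3^2\,d\tau$ is bounded in $n$.

\emph{Step 3: passage to the limit.} Let $w_n=u-u_n$. When we test the difference of the equations with $w_n$, the convective terms contribute
$$
b(w_n,u_n,w_n)+b(u_n-\varrho_n*u_n,u_n,w_n).
$$
We apply Lemma \ref{lemb} to the first term, using (i) if $\cD=\nabla$, and (ii) with $q=3$ otherwise. In both cases $\Theta(u_n)\le N(1+\|\nabla u_n\|_3^2)$. To the second term we apply H\"older's inequality. The result is
$$
\frac{d}{d\tau}\|w_n\|_2^2\le N\big(1+\|\nabla u_n\|_3^2\big)\|w_n\|_2^2+\|u_n-\varrho_n*u_n\|_6^2.
$$
By \eqref{gn} and \eqref{unif}, $\|u_n-\varrho_n*u_n\|_6\le Nn^{\vartheta-1}M^{1/p}$. Since $w_n(s)=0$, it follows that $u_n\to u$ in $C([s,T];H)$. Lower semicontinuity and Fatou's lemma now turn \eqref{smoothn} into \eqref{smooth}.
\end{proof}

\section{Uniqueness}\label{sec7}

Let $t_k=2^{-k}T$ and $I_k=(t_{k+1},t_k)$ for $k\ge0$. Under the assumptions of Proposition \ref{propsm}, for $0<c\le2$ we have $\int_{I_k}\|\nabla u\|_q^c\,dt\le Nt_k^{1-c\alpha_q}$. Therefore
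\begin{equation}\label{int}
\int_0^T\|\nabla u\|_q^c\,dt\le N\quad\text{if }\ p\le q<q^*,\quad0<c\le2,\quad c\alpha_q<1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1} for $p>11/5$]
By Corollary \ref{coreasy}, we may assume that $p<12/5$. In case (i) of Lemma \ref{lemb} we have $\Theta(u)=\|\nabla u\|_q^c$, where
$$
c=4-p\le2,\qquad p<q=\tfrac32(4-p)\le\tfrac{27}{10}<q^*.
$$
By \eqref{ab}, $c\alpha_q=(16-5p)/(5p-6)$, which is less than $1$ exactly when $p>11/5$. Hence \eqref{lip} follows from \eqref{gron} and \eqref{int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Corollary \ref{coreasy}, we may assume that $p<5/2$. We use case (ii) of Lemma \ref{lemb} with $q\in(3,q^*)$, so that $c=2q/(2q-3)\le2$. The condition $c\alpha_q<1$ reads
$$
2(5q-6)<(2q-3)(5p-6).
$$
For $q=3p/2$ it becomes $5p^2-16p+10>0$, and for $q=2p$ it becomes $20p^2-59p+30>0$. By the assumption on $p$, it thus holds for $q$ close to $q^*$. We conclude by \eqref{gron} and \eqref{int}.
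\end{proof}

When $p=11/5$, we have $c\alpha_q=1$ in the first of these proofs. Then \eqref{smooth} bounds $\int_0^T\Theta(u)\,dt$ only by $N\sum_k(\int_{I_k}\Phi(u)\,dt)^{4/5}$, which may be infinite. To get around this, we estimate $\psi(t)$ by the dissipation at all earlier times. This requires an interpolation inequality.

\begin{lemma}\label{lemint}
Let $p=11/5$, $m=88/23$, and $w\in V$. Then the potential \eqref{psi} satisfies
$$
\|\psi\|_m\le N(\Omega)\|w\|_{V^*}^{1/4}\|w\|_2^{3/4}.
$$
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection of $L_2(\Omega)$ onto $H$. Let $A$ be the linear Stokes operator in $H$, which is self-adjoint, positive, and invertible. We use two facts, valid in bounded Lipschitz domains \cite{MM}. For $0\le\sigma<1/2$, $P$ is bounded from $H^\sigma_2(\Omega)$ to $D(A^{\sigma/2})$. For $1\le\sigma<3/2$, $D(A^{\sigma/2})$ is continuously embedded in $H^\sigma_2(\Omega)\cap\mathring W^1_2(\Omega)$.

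Take $\sigma=25/88$. Since $H_2^{4\sigma}(\Omega)\subset W^1_p(\Omega)$, we have $D(A^{2\sigma})\subset V$. By duality, $\|A^{-2\sigma}w\|_2\le N\|w\|_{V^*}$. The spectral theorem then gives
$$
\|A^{-\sigma/2}w\|_2\le N\|w\|_{V^*}^{1/4}\|w\|_2^{3/4}.
$$
For a field $\varphi\in C_0^\infty(\bR^3)$, let $\zeta=\curl(-\Delta)^{-1}\varphi$. By the Calder\'on--Zygmund and Sobolev inequalities,
$$
\|\zeta\|_{H^\sigma_2(\Omega)}\le N\|\zeta\|_{W^1_{m'}(\Omega)}\le N\|\varphi\|_{m'},\qquad m'=88/65.
$$
Therefore
$$
\Big|\int\psi\cdot\varphi\,dx\Big|=\Big|\int_\Omega w\cdot P\zeta\,dx\Big|\le N\|A^{-\sigma/2}w\|_2\|\varphi\|_{m'},
$$
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} for $p=11/5$]
Here $\Omega$ is of class $C^1$, so $q^*=22/5$. Let $u,v$ be weak solutions with the same data, and let $w$, $X$, and $\psi$ be as in Section \ref{sec3}. We introduce the slowly varying majorant
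$$
a_k=\sum_{j\ge0}2^{-|j-k|/4}\int_{I_j}\big(\Phi(u)+\Phi(v)\big)\,dt.
$$
Then $\sum_ka_k<\infty$ and $a_j\le2^{|j-k|/4}a_k$. By \eqref{ab}, $\alpha_q=1-\frac6{5q}$ and $\alpha_q-\beta_q/2=\frac25+\frac3{25q}$. Hence Proposition \ref{propsm} gives
\begin{equation}\label{dy}
\Big(\frac1{t_k}\int_{I_k}\big(\|\nabla u\|_q^2+\|\nabla v\|_q^2\big)\,dt\Big)^{1/2}\le Nt_k^{-1+\frac6{5q}}a_k^{\frac25+\frac3{25q}}
\end{equation}
for $11/5\le q<22/5$. Fix an integer $K\ge0$ and set
$$
x_k=\|X\|_{L_2(I_k)},\qquad Y=\sup_{[0,t_K]}\|w\|_2+\Big(\sum_{k\ge K}x_k^2\Big)^{1/2}<\infty.
$$
The constants below do not depend on $K$.

\emph{Step 1: the tail estimate.} We subtract the equations and use \eqref{flux}. Since $1/p'=1/2+1/22$,
$$
\|w_t\|_{V^*}\le NX\big(\Phi(u)+\Phi(v)\big)^{1/22}+N\big(\|u\|_{22}+\|v\|_{22}\big)\|w\|_2.
$$
We integrate over $I_j$ with $j\ge K$. For the first term we use H\"older's inequality. For the second we use the embedding $\mathring W^1_{66/25}\subset L_{22}$ and \eqref{dy} with $q=66/25$. This yields
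$$
\int_{I_j}\|w_t\|_{V^*}\,dt\le Nt_j^{5/11}a_j^{1/22}\big(x_j+a_j^{2/5}Y\big).
$$
Recall that $w(0)=0$, and note that $\frac5{11}-\frac14(\frac1{22}+\frac25)>\frac14$. Summing over $j\ge k$, we get for $k\ge K$
\begin{equation}\label{tail}
\sup_{I_k}\|w\|_{V^*}\le Nt_k^{5/11}a_k^{1/22}\big(x_k^*+a_k^{2/5}Y\big),\qquad x_k^*:=\sum_{i\ge0}2^{-i/4}x_{k+i}.
\end{equation}
Like the tails in \cite[Lemma 5.1]{DK}, $x_k^*$ is dominated by a maximal function, here that of the sequence $(x_j)_{j\ge K}$. In particular,
\begin{equation}\label{max}
\sum_{k\ge K}(x_k^*)^2\le NY^2.
\end{equation}

\emph{Step 2: the convective term.} Let $m=88/23$ and $q=132/35$, so that $\frac1m+\frac9{10q}+\frac12=1$ and $q<q^*$. By \eqref{bpsi} and Lemma \ref{lemint},
$$
|b(w,u,w)|\le\|\psi\|_m\|\nabla u\|_q^{9/10}X\le N\|w\|_{V^*}^{1/4}\|w\|_2^{3/4}\|\nabla u\|_q^{9/10}X.
$$
By \eqref{dy},
$$
\Big(\int_{I_k}\|\nabla u\|_q^{9/5}\,dt\Big)^{1/2}\le Nt_k^{1/2}\big(t_k^{-15/22}a_k^{19/44}\big)^{9/10}=Nt_k^{-5/44}a_k^{171/440}.
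$$
We combine these two bounds with \eqref{tail}. The powers of $t_k$ cancel, and $\frac{171}{440}+\frac1{88}=\frac25$. Thus for $k\ge K$,
$$
\int_{I_k}|b(w,u,w)|\,dt\le Na_k^{2/5}x_k(x_k^*)^{1/4}Y^{3/4}+Na_k^{1/2}x_kY.
$$

\emph{Step 3: summation.} Let $\varepsilon_K=\sum_{k\ge K}a_k$. By H\"older's inequality with the exponents $8/3,2,8$, and by \eqref{max},
$$
\sum_{k\ge K}a_k^{2/5}x_k(x_k^*)^{1/4}\le N\Big(\sum_{k\ge K}a_k^{16/15}\Big)^{3/8}Y^{5/4}\le N\varepsilon_K^{2/5}Y^{5/4}.
$$
Also $\sum_{k\ge K}a_k^{1/2}x_k\le\varepsilon_K^{1/2}Y$. It now follows from \eqref{energy} that
$$
Y^2\le N\int_0^{t_K}|b(w,u,w)|\,dt\le N\big(\varepsilon_K^{2/5}+\varepsilon_K^{1/2}\big)Y^2.
$$
Since $\varepsilon_K\to0$, we have $Y=0$ for $K$ large, that is, $u=v$ on $[0,t_K]$. Finally, $\Theta(u)=\|\nabla u\|_{27/10}^{9/5}$ is integrable over $(t_K,T)$ by \eqref{dy}. Hence \eqref{gron} with $s=t_K$ shows that $u=v$ on $[0,T]$.
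\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} E. Acerbi, G. Mingione, Gradient estimates for a class of parabolic systems, \emph{Duke Math. J.} \textbf{136} (2007), 285--320.

\bibitem{BdV} H. Beir\~ao da Veiga, P. Kaplick\'y, M. R\r{u}\v{z}i\v{c}ka, Boundary regularity of shear thickening flows, \emph{J. Math. Fluid Mech.} \textbf{13} (2011), 387--404.

\bibitem{Br} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{BS} R. M. Brown, Z. Shen, Estimates for the Stokes operator in Lipschitz domains, \emph{Indiana Univ. Math. J.} \textbf{44} (1995), 1183--1206.

\bibitem{BEKP} M. Bul\'{\i}\v{c}ek, F. Ettwein, P. Kaplick\'y, D. Pra\v{z}\'ak, On uniqueness and time regularity of flows of power-law like non-Newtonian fluids, \emph{Math. Methods Appl. Sci.} \textbf{33} (2010), 1995--2010.

\bibitem{BKP} M. Bul\'{\i}\v{c}ek, P. Kaplick\'y, D. Pra\v{z}\'ak, Uniqueness and regularity of flows of non-Newtonian fluids with critical power-law growth, \emph{Math. Models Methods Appl. Sci.} \textbf{29} (2019), 1207--1225.

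\bibitem{BMS} J. Burczak, S. Modena, L. Sz\'ekelyhidi, Non uniqueness of power-law flows, \emph{Comm. Math. Phys.} \textbf{388} (2021), 199--243.

\bibitem{BC} S.-S. Byun, N. Cho, Global estimates of generalized non-Newtonian Stokes systems on non-smooth domains, arXiv:1903.06196.

\bibitem{CP} L. A. Caffarelli, I. Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form, \emph{Comm. Pure Appl. Math.} \textbf{51} (1998), 1--21.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated compactness and Hardy spaces, \emph{J. Math. Pures Appl.} \textbf{72} (1993), 247--286.

\bibitem{DM} E. DiBenedetto, J. Manfredi, On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems, \emph{Amer. J. Math.} \textbf{115} (1993), 1107--1134.

\bibitem{DiK} L. Diening, P. Kaplick\'y, $L^q$ theory for a generalized Stokes system, \emph{Manuscripta Math.} \textbf{141} (2013), 333--361.

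\bibitem{DK} H. Dong, D. Kim, On $L_p$-estimates for a class of non-local elliptic equations, \emph{J. Funct. Anal.} \textbf{262} (2012), 1166--1199.

\bibitem{Ga} G. P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}, 2nd ed., Springer, 2011.

\bibitem{Iw} T. Iwaniec, Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators, \emph{Studia Math.} \textbf{75} (1983), 293--312.

\bibitem{Kr} N. V. Krylov, Parabolic and elliptic equations with VMO coefficients, \emph{Comm. Partial Differential Equations} \textbf{32} (2007), 453--475.

\bibitem{La} O. A. Ladyzhenskaya, \emph{The mathematical theory of viscous incompressible flow}, 2nd ed., Gordon and Breach, 1969.

\bibitem{Li} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem{MNRR} J. M\'alek, J. Ne\v{c}as, M. Rokyta, M. R\r{u}\v{z}i\v{c}ka, \emph{Weak and measure-valued solutions to evolutionary PDEs}, Chapman \& Hall, 1996.

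\bibitem{MNR} J. M\'alek, J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka, On weak solutions to a class of non-Newtonian incompressible fluids in bounded three-dimensional domains: the case $p\ge2$, \emph{Adv. Differential Equations} \textbf{6} (2001), 257--302.

\bibitem{MM} M. Mitrea, S. Monniaux, The regularity of the Stokes operator and the Fujita--Kato approach to the Navier--Stokes initial value problem in Lipschitz domains, \emph{J. Funct. Anal.} \textbf{254} (2008), 1522--1574.

\bibitem{Sa} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, \emph{J. Funct. Anal.} \textbf{152} (1998), 176--201.

\bibitem{Sh} Z. Shen, Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators, \emph{Ann. Inst. Fourier} \textbf{55} (2005), 173--197.

\bibitem{Sho} R. E. Showalter, \emph{Monotone operators in Banach space and nonlinear partial differential equations}, Amer. Math. Soc., 1997.

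\bibitem{We} H. C. Wente, An existence theorem for surfaces of constant mean curvature, \emph{J. Math. Anal. Appl.} \textbf{26} (1969), 318--344.

\end{thebibliography}

\end{document}
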